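\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\de}{\partial}
\renewcommand{\d}{\delta}
\newcommand{\bL}{\bar L}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sP}{\mathsf{P}}

\title[A harmonic map heat flow with no backward limit]{A harmonic map heat flow into an analytic manifold with no backward limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\footnotesize{\bf Abstract.} We construct a closed real-analytic Riemannian manifold $N$ and a smooth harmonic map heat flow $u:S^5\times\R\to N$ of bounded energy which does not converge as $t\to-\infty$. Its backward limit points in the strong $W^{1,2}$ topology fill an arc of harmonic maps, all singular along the same $2$-sphere. Consequently no inequality of \L ojasiewicz--Simon type, however weak, holds near these maps.}

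\section{Introduction}

Let $M$ and $N$ be closed Riemannian manifolds. For $v:M\to N$, let $E(v)=\frac12\int_M|dv|^2$ be the energy and $\mathcal T(v)$ the tension field. We consider smooth solutions of the harmonic map heat flow of Eells and Sampson \cite{ES},
\begin{equation}\label{flow}
\de_tu=\mathcal T(u),
\end{equation}
which are defined for all negative times and have bounded energy. Such a solution converges weakly to harmonic maps along suitable sequences $t_i\to-\infty$. The problem is to decide whether the limit can depend on the sequence.

For targets that are only smooth, limits of this kind need not be unique. White \cite{Wh} showed this for tangent maps, and Topping \cite{To1} for the flow as $t\to+\infty$. When $N$ is real-analytic, Simon \cite{Si} proved that near every smooth harmonic map $v_0$, in a strong topology, one has
\begin{equation}\label{LS}
|E(v)-E(v_0)|^{1-\gamma}\le C\,\|\mathcal T(v)\|_{L^2}\qquad\text{for some }\gamma\in(0,\tfrac12].
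\end{equation}
Hence the flow converges, in either direction of time, whenever $|du|$ stays bounded. See Choi and Mantoulidis \cite{CM} for ancient gradient flows with a smooth backward limit. When $M$ is a surface, \eqref{LS} has been extended to certain bubbling configurations \cite{To1,To2,MRS}. This leaves the question of whether analyticity still forces convergence when singularities form in the limit. For ancient solutions the answer is negative, even if no energy is lost in the limit.

We write $S^5=\{(x,y)\in\R^3\times\R^3:|x|^2+|y|^2=1\}$ for the round sphere, and $\mathbb T=\R/2\pi\mathbb Z$.

\begin{Theorem}\label{th:main}
There exist a real-analytic metric on $N=S^5\times S^5\times\mathbb T\times\mathbb T$ and a smooth solution $u:S^5\times\R\to N$ of \eqref{flow} with the following properties. The energy of $u$ is bounded, and $\{u(t):t\le0\}$ is relatively compact in $W^{1,2}$. The limit points of $u(t)$ as $t\to-\infty$ are exactly the weakly harmonic maps
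\begin{equation}\label{uth}
u_\theta(x,y)=\Big(\big(\tfrac{x}{|x|},0\big),\,(x,y),\,0,\,\theta\Big),\qquad -\frac\pi2\le\theta\le\frac\pi2 .
\end{equation}
\end{Theorem}

The example excludes \eqref{LS}, and also its logarithmic and Kurdyka-type \cite{Ku} weakenings.

\begin{Theorem}\label{th:KL}
Let $N$ be as in Theorem \ref{th:main}, let $|\theta|\le\pi/2$ and let $\varepsilon>0$. There is no function $\Psi\in C^0[0,\varepsilon)\cap C^1(0,\varepsilon)$ such that
$$
\Psi'\big(E(u_\theta)-E(v)\big)\,\|\mathcal T(v)\|_{L^2}\ge1
$$
for all smooth $v$ with $\|v-u_\theta\|_{W^{1,2}}<\varepsilon$ and $0<E(u_\theta)-E(v)<\varepsilon$.
\end{Theorem}

Adding flat variables to the domain gives the following.

\begin{Corollary}
In every dimension $n\ge5$ there is a smooth ancient harmonic map heat flow of bounded energy, from a closed real-analytic $n$-manifold into a closed real-analytic manifold, which has no limit in $L^2$ as $t\to-\infty$.
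\end{Corollary}

The construction starts from an explicit family of harmonic maps, indexed by $L\in\R$, which becomes singular along $\Sigma=\{x=0\}$ as $L\to+\infty$. A very small perturbation of the target metric makes $L$ increase in the backward time $\tau=-t$, at a speed $D(L)$. In the direction of the first circle factor, the Jacobi operator converges to $-\Delta-2|x|^{-2}$. Since $2$ exceeds the Hardy constant $\frac14$ of a submanifold of codimension three, eigenvalues $\mu_j(L)$ cross zero at infinitely many values $L_j\to\infty$. Near $L_j$, the parameter $L$, the amplitude $a$ of the $j$-th eigenfunction and the angle $\theta$ obey approximately
$$
\dot L=D(L)-B_ja^2,\qquad \dot a=\mu_j(L)\,a,\qquad \dot\theta=C_j\,a\cos\theta ,
$$
where $B_j>0$ and $C_j$ is tiny. The first two equations have two saddle points, $L=L_j$, $a=\pm(D/B_j)^{1/2}$. A trajectory can wait near either of them for as long as we wish, and then move on. During the wait, $\theta$ turns in the direction selected by the sign of $a$. We realize an infinite sequence of such choices by one fixed point argument.

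The equivariant ansatz is Smith's join construction \cite{Sm}. The link between Hardy's inequality and the instability of $x/|x|$ goes back to J\"ager and Kaul \cite{JK}. Bizo\'n and Chmaj \cite{BC} and Corlette and Wald \cite{CW} found the infinite sequences of smooth harmonic maps that accompany this instability. Our saddle points are of the same nature.

We stress that the mechanism works only in the direction of increasing energy. We do not decide whether, for analytic targets, limits as $t\to+\infty$ or tangent maps at a point are unique. Nor do we treat domains of dimension less than five.

\section{Preliminaries and Notations}

On $S^5$ we put $r=|x|=\sin\phi$, $s=|y|=\cos\phi$ and $\sigma=\log(r/s)$. All functions on $S^5$ will depend on $\phi$ only. Integrals without a specified domain are over $S^5$, and $\fint$ is the mean. We have
$$
\Delta=\de_\phi^2+2\,\frac{s^2-r^2}{rs}\,\de_\phi,\qquad \de_\phi\sigma=\frac1{rs},\qquad \Delta\sigma=\frac1{r^2}-\frac1{s^2}.
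$$
The function $p_L=e^{2L}r^2/(e^{2L}r^2+s^2)$ satisfies
\begin{equation}\label{pL}
\de_Lp_L=2p_L(1-p_L),\qquad r^2(1-p_L)=e^{-2L}s^2p_L,\qquad p_L\le e^{2|L|}r^2 .
\end{equation}

\subsection{The target and the reduced system}
A point of $N$ is written $((X,Y),(X',Y'),b,\theta)$. We set $p=|X|^2=\sin^2(\alpha/2)$ and $q=|X'|^2=\sin^2\beta$. The metric depends on integers $K\ge2$ and $m>4K$, on $\kappa\in(0,1)$, and on a small $\eta>0$. Put
\begin{gather*}
\Pi(p)=-\int_p^1(1-z)^{K-1}(z-\kappa)\,dz,\\
\Phi_1=-p^2\sin^2b,\qquad \Phi_2=\eta\, q^K\Pi(p)+\eta^4q^m(1-p)^{4K}\sin b\,\sin\theta,\qquad\Phi=\Phi_1+\Phi_2 .
\end{gather*}
Let $g_X$ be the pull-back of the round metric of $S^2$ by $X/|X|$, and define $g_Y,g_{X'},g_{Y'}$ likewise. We set
\begin{align*}
g_N={}&d\alpha^2+(4p-2p^2+\Phi_1)\,g_X+\big(4(1-p)-2(1-p)^2\big)\,g_Y\\
&+d\beta^2+(q+\Phi_2)\,g_{X'}+(1-q)\,g_{Y'}+db^2+d\theta^2 .
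\end{align*}
The tensors $d\alpha^2+4pg_X+4(1-p)g_Y$ and $d\beta^2+qg_{X'}+(1-q)g_{Y'}$ are round metrics. Moreover $p^2g_X=|X|^2|dX|^2-(X\cdot dX)^2$ is polynomial, and so are $(1-p)^2g_Y$ and $q^2g_{X'}$. Thus $g_N$ is real-analytic. It is positive definite for small $\eta$, because $4p-2p^2+\Phi_1\ge p$.

We look for solutions of the form
\begin{equation}\label{ansatz}
u=\Big(\frac{(e^\ell x,y)}{|(e^\ell x,y)|},\ \frac{(e^hx,y)}{|(e^hx,y)|},\ b,\ \theta\Big),
\end{equation}
where $\ell,h,b,\theta$ are real functions of $\phi$ and $\tau=-t$. Along $u$ we have $p=p_\ell$, $q=p_h$, $\tan(\alpha/2)=e^{\sigma+\ell}$ and $\tan\beta=e^{\sigma+h}$. With $v=(\alpha,\beta,b,\theta)$,
$$
E(u)=\int\frac12|\nabla v|^2+\frac F{r^2}+\frac G{s^2},\qquad F=4p-2p^2+q+\Phi,\quad G=2(1-p^2)+1-q .
$$
By $O(3)\times O(3)$-equivariance, \eqref{flow} reduces to $\de_\tau v+\Delta v=r^{-2}\nabla_vF+s^{-2}\nabla_vG$. We divide the first of these equations by $\sin\alpha$ and the second by $\sin\beta\cos\beta$. They become
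\begin{align*}
\de_\tau\ell+\Delta\ell+(1-2p)\big(2\nabla\sigma\cdot\nabla\ell+|\nabla\ell|^2\big)&=\frac{\Phi_p}{2r^2},\\
\de_\tau h+\Delta h+(1-2q)\big(2\nabla\sigma\cdot\nabla h+|\nabla h|^2\big)-\frac{2(e^{2h}-1)}{e^{2h}r^2+s^2}&=\frac{2\Phi_q}{r^2}.
\end{align*}
Introduce the operators
$$
A_L=-\Delta-2(1-2p_L)\nabla\sigma\cdot\nabla,\qquad H_L=-\Delta-\frac{2p_L^2}{r^2}.
$$
For any function $L=L(\tau)$, the system can be written as
\begin{equation}\label{sys}
\begin{aligned}
(\de_\tau-A_L)\ell&=R_1:=\frac{\Phi_p}{2r^2}-(1-2p)|\nabla\ell|^2+4\,\frac{p-p_L}{rs}\,\de_\phi\ell,\\
(\de_\tau-A_0-4)h&=R_2:=\frac{2\Phi_q}{r^2}-(1-2q)|\nabla h|^2+4\,\frac{q-r^2}{rs}\,\de_\phi h+\frac{2(e^{2h}-1)}{e^{2h}r^2+s^2}-4h,\\
(\de_\tau-H_L)b&=R_3:=\frac{\Phi_b+2p_L^2b}{r^2},\\
(\de_\tau+\Delta)\theta&=R_4:=\frac{\Phi_\theta}{r^2}.
\end{aligned}
\end{equation}

A function of $\phi$ is also an invariant function on $S^9\subset\R^5\times\R^5$, and
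$$
A_L=-\Delta_{S^9}+4\,\frac{p_L-r^2}{rs}\,\de_\phi .
$$
The last coefficient is bounded by $Ce^{|L|}$. The operator $A_L$ is self-adjoint for the measure $p_L(1-p_L)\,d\mathrm{vol}_{S^5}$, which is a multiple of $(e^{2L}r^2+s^2)^{-2}\,d\mathrm{vol}_{S^9}$. We denote by $\pi_L$ the mean with respect to this measure. By comparison with $S^9$, the first nonzero eigenvalue of $A_L$ is at least $ce^{-4|L|}$.

\subsection{The drift and the choice of constants}
Define
$$
\d(L)=\eta\,e^{-2KL},\qquad D(L)=\pi_L\Big[\frac\eta2\,r^{2K-2}\,\Pi'(p_L)\Big].
$$

\begin{Lemma}\label{le:drift}
One can choose $\kappa=\kappa(K)$ so that $D$ has a simple zero $L_0=L_0(K)<0$ and, for $L\ge L_0$,
$$
D(L)\ge c\,\d(L)\min(1,L-L_0).
$$
Moreover $|D|+|D'|+|D''|\le Ce^{2L}\d$ for $L\ge L_0-1$. The constants $c,C>0$ depend only on $K$.
\end{Lemma}

\begin{proof}
We have $D=\frac\eta2(m_2-\kappa m_1)\big/\int p_L(1-p_L)$, where by \eqref{pL}
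$$
m_i(L)=\int r^{2K-2}(1-p_L)^Kp_L^i=e^{-2KL}\int r^{-2}s^{2K}p_L^{K+i}.
$$
The functions $r^{-2}$ and $s^{-2}$ are integrable. Hence, as $L\to+\infty$, both $e^{2KL}m_1$ and $e^{2KL}m_2$ tend to the same positive limit. As $L\to-\infty$ we use $e^{-2L}p_L\le s^{-2}$ to see that $e^{-2L}m_1$ has a positive limit, while $e^{-2L}m_2\to0$. Let $\kappa$ be a regular value of $m_2/m_1$ with $0<\kappa<\inf_{L\ge0}m_2/m_1$, and let $L_0$ be the largest solution of $m_2/m_1=\kappa$. This gives the lower bound. The upper bounds follow from \eqref{pL} and $\int p_L(1-p_L)\ge ce^{-2|L|}$.
\end{proof}

\noindent\textbf{Convention.} The parameter $L$ will always lie in $[L_0-1,\infty)$. We write $P\lesssim Q$, or $P=O(Q)$, when
$$
|P|\le C\,e^{C_0L}\,Q ,
$$
where $C_0$ is an \emph{absolute} constant and $C$ depends only on $K$. We write $P\approx Q$ when $P\lesssim Q$ and $Q\lesssim P$. Only finitely many such estimates will occur. We first fix $K\ge50C_0$ for all of them, then $\kappa$ and $m$ (depending on $K$), and finally we take $\eta$ small. Then $Ce^{C_0L}\le\d^{-0.01}$, so that
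\begin{equation}\label{rule}
P\lesssim\d^a\quad\Longrightarrow\quad|P|\le\d^{a-0.01}.
\end{equation}
A quantity is called \emph{negligible} if it is $O(\d^a)$ for every $a$.

\subsection{The spectrum of $H_L$}
Let $\mu_0(L)<\mu_1(L)<\cdots$ be the eigenvalues of $H_L$ on functions of $\phi$. They are simple, and we normalize the eigenfunctions $\psi_j(L)$ to equal $1$ at $\phi=\pi/2$. By \eqref{pL},
\begin{equation}\label{FH}
\mu_j'(L)=-8\int\frac{p_L^2(1-p_L)}{r^2}\,\psi_j^2\ \Big/\int\psi_j^2\ <0 .
\end{equation}
Testing with a constant gives $\mu_0<0$. For $L\le0$ we have $p_L^2\le r^2$, and hence $\mu_1\ge12-2$.

\begin{Lemma}\label{le:spec}
For $j\ge1$, the function $\mu_j$ has a unique zero $L_j>0$. Moreover:
\begin{enumerate}
\item $L_j=2\pi j/\sqrt7$ up to a bounded error, and $L_{j+1}-L_j\gtrsim1$.
\item For $L\ge0$, two eigenvalues of $H_L$ in $[-1,1]$ are at distance $\gtrsim1$. If $|\mu_j(L)|\le1$, then
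$$
-\mu_j'\approx1,\qquad\|\psi_j\|_{L^2}\gtrsim1,\qquad|\mu_j''|+\|\psi_j\|_{C^1}+\|\de_L\psi_j\|_{L^\infty}\lesssim1,
$$
and $B_j(L):=\pi_L[p_L\psi_j(L)^2/r^2]$ satisfies $B_j\approx1$ and $B_j'\lesssim1$.
\item One can choose $m=m(K)>4K$ so that
$$
I_j:=\fint r^{2m-8K-2}\,s^{8K}\,p_{L_j}^{4K}\,\psi_j(L_j)
$$
has a nonzero limit as $j\to\infty$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $L\ge0$ and $|\mu|\le1$. In this proof $c,C,T$ are absolute constants, and primes on $V$ denote $\de_\sigma$. With $\varrho=rs=(2\cosh\sigma)^{-1}$, the equation $(H_L-\mu)V=f$ reads
\begin{equation}\label{SL}
(\varrho V')'+\varrho\,QV=-\varrho^3f,\qquad Q=2p_L^2s^2+\mu\varrho^2 .
\end{equation}
Here $|Q|\le C\min(1,e^{-2\sigma},e^{2(\sigma+L)})$.

Take $\mu=0$ and $f=0$. Then $\varrho^{1/2}V$ solves $W''+\tilde QW=0$, where
$$
\Big|\tilde Q-2\cdot\mathbf 1_{[-L,0]}+\tfrac14\Big|\le C\big(e^{-2|\sigma|}+e^{-2|\sigma+L|}\big).
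$$
The right-hand side has bounded integral, so the Pr\"ufer angle shows that a solution has $\frac{\sqrt7}{2\pi}L$ zeros in $[-L,0]$, up to a bounded error. It has boundedly many other zeros, because $\tilde Q<0$ outside $[-L-T,T]$ for $T$ large. By Sturm's oscillation theorem, $H_L$ has $\frac{\sqrt7}{2\pi}L$ negative eigenvalues, up to a bounded error. Together with \eqref{FH}, this gives the existence of $L_j$ and its asymptotics.

Next we claim that every smooth function $V$ of $\phi$ on $S^5$ satisfies
\begin{equation}\label{apriori}
\|V\|_{L^\infty}\le Ce^{CL}\big(|V|_{\phi=\pi/2}|+\|f\|_{L^\infty}\big),\qquad f=(H_L-\mu)V .
\end{equation}
Integrating \eqref{SL} from $+\infty$ gives, for $\sigma\ge T$,
\begin{equation}\label{tail}
|V'(\sigma)|\le Ce^{-2\sigma}\Big(\sup_{[T,\infty)}|V|+\|f\|_{L^\infty}\Big).
\end{equation}
For $T$ large this bounds $V$ and $V'$ on $[T,\infty)$. Gronwall's lemma extends the bound to $[-L-T,T]$, with a factor $Ce^{CL}$. Integrating from $-\infty$ gives the analogue of \eqref{tail} on $(-\infty,-L-T]$, with the factor $e^{2(\sigma+L)}$. This proves \eqref{apriori}.

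Suppose $|\mu_j|\le1$. By \eqref{apriori} and elliptic estimates, $\|\psi_j\|_{C^1}\lesssim1$. By \eqref{tail}, $\psi_j\ge\frac12$ for $\sigma\ge T$ if $T$ is large. This gives $\|\psi_j\|_{L^2}\ge c$, $B_j\approx1$ and, by \eqref{FH}, $-\mu_j'\approx1$. Applying \eqref{apriori} to $\de_L\psi_j$, which vanishes at $\phi=\pi/2$, we get $\|\de_L\psi_j\|_{L^\infty}\lesssim1$. The bounds on $\mu_j''$ and $B_j'$ follow by differentiation. If $i\ne j$ and also $|\mu_i|\le1$, orthogonality and \eqref{apriori} give
$$
c\le\|\psi_i-\psi_j\|_{L^2}\lesssim|\mu_i-\mu_j| .
$$
This proves (2). In particular $\mu_{j+1}(L_j)\gtrsim1$. Since $|\mu_{j+1}'|\le8e^{2L}$, we obtain $L_{j+1}-L_j\gtrsim1$.

Finally, \eqref{tail} and Gronwall's lemma give $|\psi_j(L_j)|\le Cr^{-C}$ uniformly in $j$. They also show that $\psi_j(L_j)$ converges, locally uniformly on $\{r>0\}$, to the solution $\psi_\infty$ of $\Delta\psi_\infty+2r^{-2}\psi_\infty=0$ which is regular and equal to $1$ at $\phi=\pi/2$. Thus $I_j\to\fint r^{2m-8K-2}s^{8K}\psi_\infty$ for all large $m$. By the Weierstrass approximation theorem, these moments cannot vanish for all large $m$.
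\end{proof}

\subsection{Construction of an approximate solution}
For $j\ge1$ put
$$
\d_j=\d(L_j),\qquad w_j=\d_j^{0.4},\qquad a_j=\pm\big(D(L_j)/B_j(L_j)\big)^{1/2}.
$$
Then $|a_j|\approx\d_j^{1/2}$, and $\d\approx\d_j$ on $[L_{j-1},L_{j+1}]$. By \eqref{rule}, the intervals $|L-L_j|\le4w_j$ are disjoint and much shorter than the gaps between them, and $|\mu_j|\le1$ on them.

Fix $j_0=j_0(K)$ such that $|I_j|$ is bounded away from zero for $j\ge j_0$. Let $\varepsilon_j=0$ for $j<j_0$. For $j\ge j_0$ choose $\varepsilon_j=\pm1$ in such a way that
\begin{equation}\label{signs}
\limsup_{j\to\infty}\sum_{i\le j}\varepsilon_i=+\infty,\qquad\liminf_{j\to\infty}\sum_{i\le j}\varepsilon_i=-\infty .
\end{equation}
For $j\ge j_0$ we define the sign of $a_j$ and the waiting time $T_j>0$ by
\begin{equation}\label{Tj}
a_j\,\d_j^4\,I_j\,T_j=\varepsilon_j ,
\end{equation}
so that $T_j\approx\d_j^{-4.5}$. For $j<j_0$ we take $a_j>0$ and $T_j=\d_j^{-3}$. In all cases $T_j\ge\d_j^{-3}$. We set $\tau_0=0$ and $\tau_j=\tau_{j-1}+T_j$.

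For $d:=|L-L_j|\le4w_j$, define $Z_j(L)\in(0,1]$ by
$$
Z_j^2-1-\log Z_j^2=U:=-2\int_{L_j}^L\frac{\mu_j}{D}.
$$
We have $U\ge0$ and $U\approx d^2/\d$. The function $Z_j$ is smooth away from $L_j$, and
\begin{equation}\label{sep}
D\,(1-Z_j^2)\,Z_j'=\mu_jZ_j .
\end{equation}
Also $Z_j^2\le e^{-U}$, and $1-Z_j^2$ is comparable to $\min(1,U^{1/2})$. Therefore
\begin{equation}\label{Zest}
1-Z_j^2\approx\min(1,d\,\d^{-1/2}),\qquad Z_j'\lesssim\d^{-1/2},\qquad d\,Z_j\lesssim\d^{1/2},
\end{equation}
and $Z_j,Z_j',Z_j''$ are negligible for $d\ge w_j$.

Fix $\chi\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$. Put $\chi_j(L)=\chi((L-L_j)/w_j)$ and
$$
k=D\Big(1-\sum_{j\ge1}\chi_jZ_j^2\Big).
$$
Near $L_j$, $j\ge1$, we have $k\approx\min(\d,\d^{1/2}d)$. For $i\ge0$ let $\gamma_i:\R\to(L_i,L_{i+1})$ be the solution of
$$
\dot\gamma_i=k(\gamma_i),\qquad\gamma_i(\tau_i)=\tfrac12(L_i+L_{i+1}).
$$
It comes within $\d_j^{1/2}$ of an endpoint $L_j$, $j\ge1$, in a time $O(\d_j^{-1})$. After that it converges exponentially, at a rate $\gtrsim\d_j^{1/2}$. Hence $\gamma_{j-1}-L_j$ and $\gamma_j-L_j$ are negligible on
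$$
P_j=[\tau_{j-1}+\d_j^{-1.1},\ \tau_j-\d_j^{-1.1}] .
$$

Let $(\Xi_i)_{i\ge0}$ be a smooth partition of unity on $\R$ which passes monotonically from $\Xi_{j-1}=1$ to $\Xi_j=1$ in the middle third of $[\tau_{j-1},\tau_j]$, with derivatives at most $C/T_j$. We define
$$
\bL=\sum_i\Xi_i\gamma_i,\qquad J_j=\{\tau:|\bL(\tau)-L_j|\le2w_j\},\qquad J=\bigcup_{j\ge1}J_j .
$$
The function $\bL$ increases from $L_0$ to $+\infty$. Let $z=\Xi_{j-1}Z_j(\gamma_{j-1})+\Xi_jZ_j(\gamma_j)$ on $J_j$, and $z=0$ outside $J$. By \eqref{sep}, up to negligible errors,
\begin{equation}\label{approx}
\dot{\bL}=D(\bL)(1-z^2)\ \text{ on }\R,\qquad z=Z_j(\bL)\ \text{ and }\ \dot z=\mu_j(\bL)z\ \text{ on }J_j .
\end{equation}
From now on $\d$ stands for $\d(\bL(\tau))$, and the symbol $\lesssim$ refers to $L=\bL(\tau)$. Note that $\dot{\bL}\lesssim\d$.

\section{The linearized problem}

We begin with the linearization of \eqref{approx}. Let $\varpi=\d^{1.45}$ on $J$ and $\varpi=\d^{1.85}$ outside $J$.

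\begin{Lemma}\label{le:ode}
Let $f$ and $g$ be measurable, with $|f|\le\varpi$ on $\R$ and $g\lesssim\d^{0.95}$ on $J$. There are locally Lipschitz functions $\lambda$ on $\R$ and $\omega$ on $J$, depending linearly on $(f,g)$, such that (with $\omega=0$ outside $J$)
\begin{equation}\label{lin}
\begin{aligned}
\dot\lambda&=D'(\bL)(1-z^2)\lambda-2D(\bL)z\omega+f+O(\d^2)&&\text{on }\R,\\
\dot\omega&=\mu_j'(\bL)z\lambda+\mu_j(\bL)\omega+g+O(\d^2)&&\text{on }J_j .
\end{aligned}
\end{equation}
They satisfy $\lambda\lesssim\d^{0.85}$ and $\omega\lesssim\d^{0.35}$. On the part of $J_j$ where $|\bL-L_j|\ge w_j$, one has $\omega\lesssim\d^{0.45}$.
\end{Lemma}

\begin{proof}
Fix $i\ge0$. We first solve \eqref{lin} along $\gamma=\gamma_i$, with sources $f_i=\Xi_if$ and $g_i=\Xi_ig$. For $j\in\{i,i+1\}$ with $j\ge1$, the set $\{|\gamma-L_j|\le2w_j\}$ is a half-line. On it we write $Z,\mu,D$ for $Z_j(\gamma),\mu_j(\gamma),D(\gamma)$. By \eqref{sep},
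$$
\hat\mu:=\mu+2DZZ'=\mu\,\frac{1+Z^2}{1-Z^2}.
$$
By \eqref{Zest}, $|\hat\mu|\gtrsim\d^{1/2}$. Moreover $\hat\mu$ is negative on the left half-line and positive on the right one. Integrating from the infinite end, we obtain on each half-line a solution of
$$
\dot{\hat\omega}=\hat\mu\,\hat\omega+g_i-Z'f_i\qquad\text{with}\qquad\hat\omega\lesssim\d^{-1/2}\d^{0.95}=\d^{0.45}.
$$
Put $\tilde f=f_i-2DZ\hat\omega$ on the half-lines and $\tilde f=f_i$ elsewhere. Then $\tilde f\lesssim\d^{1.45}$ on the half-lines and $\tilde f\lesssim\d^{1.85}$ elsewhere. Let
$$
\lambda_i(\tau)=k(\gamma(\tau))\int_{\tau_i}^\tau\frac{\tilde f}{k(\gamma)}\,d\tau' ,\qquad\omega_i=Z'\lambda_i+\hat\omega .
$$
Thus $\dot\lambda_i=k'(\gamma)\lambda_i+\tilde f$.

To estimate $\lambda_i$ we substitute $d\tau'=dL/k$. The complement of the half-lines contributes $O(\d^{-1}\d^{1.85})$. This remains true near $L_0$, where $k\approx\d\,(L-L_0)$. A half-line contributes
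$$
\lesssim\d^{1.45}\min(\d,\d^{1/2}d)\int_d^{2w_j}\Big(\frac1{\d^2}+\frac1{\d\,\rho^2}\Big)d\rho\lesssim\d^{1.45}\big(\d^{-0.6}+\d^{-0.5}\big),
$$
where $d=|\gamma(\tau)-L_j|$. Hence $\lambda_i\lesssim\d^{0.85}$. By \eqref{Zest}, $\omega_i$ satisfies the stated bounds.

Where $\chi_j(\gamma)=1$ we have $k'=D'(1-Z^2)-2DZZ'$ and $kZ'=\mu Z$. Therefore
\begin{align*}
\dot\lambda_i&=D'(1-Z^2)\lambda_i-2DZ\omega_i+f_i,\\
\dot\omega_i&=(kZ')'\lambda_i+Z'\tilde f+\dot{\hat\omega}=\mu'Z\lambda_i+\mu\,\omega_i+g_i .
\end{align*}
Elsewhere the corresponding equations hold up to negligible errors.

Choose cut-off functions $\tilde\Xi_i$ equal to $1$ on the support of $\Xi_i$, which fall to $0$ inside the middle halves of the adjacent intervals $[\tau_{j-1},\tau_j]$, with derivatives at most $C/T_j\le C\d_j^3$. On the support of $\tilde\Xi_i$, the difference $\gamma_i-\bL$ is negligible and vanishes outside $J$. So $\lambda=\sum\tilde\Xi_i\lambda_i$ and $\omega=\sum\tilde\Xi_i\omega_i$ have the required properties.
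\end{proof}

Let now $L(\tau)$ be locally Lipschitz, with $|L-\bL|\le1$ and $\dot L\lesssim\d$. We consider four families of operators $\sA_\tau$, each with an operator $\sP_\tau$ of rank at most one and a weight $\nu$:
$$
\begin{array}{llll}
(1)&\sA_\tau=A_{L(\tau)},&\sP_\tau=\pi_{L(\tau)},&\nu=1;\\[2pt]
(2)&\sA_\tau=A_0+4,&\sP_\tau=0,&\nu=1;\\[2pt]
(3)&\sA_\tau=H_{\bL(\tau)},\quad&\sP_\tau f=\sum_{j\ge1}\chi_j(\bL)\,\dfrac{\langle f,\psi_j(\bL)\rangle}{\|\psi_j(\bL)\|_{L^2}^2}\,\psi_j(\bL),\quad&\nu=\d^{0.4};\\[8pt]
(4)&\sA_\tau=-\Delta,&\sP_\tau f=\fint f,&\nu=1 .
\end{array}
$$
The first two act on $S^9$ and the last two on $S^5$. The $C^1$ norm of a function of $\phi$ is the same on both spheres.

\begin{Lemma}\label{le:pde}
In each case there are linear operators $\G$ and $\E$ such that, if $|f(\phi,\tau)|\le\d^a$ with $0<a\le4$, then
$$
(\de_\tau-\sA_\tau)\G f=f-\sP_\tau f+\E f,\qquad\|\G f(\tau)\|_{C^1}\lesssim\d^a\nu^{-1},\qquad\E f\lesssim\d^{a+1}\nu^{-2}.
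$$
The function $\G f$ is locally in $W^{2,1}_e$ for every exponent $e<\infty$. In cases {\rm(2)} and {\rm(4)}, $\E=0$.
\end{Lemma}

\begin{proof}
Let $n\in\mathbb Z$. The operator $\sP_n$ commutes with $\sA_n$. On the range of $1-\sP_n$, the spectrum of $\sA_n$ avoids an interval $(-\nu_n,\nu_n)$ with $\nu(n)\lesssim\nu_n\le1$. In case (3) this follows from Lemma \ref{le:spec}. Indeed, $|\mu_j(L)|\gtrsim\min(1,|L-L_j|)$ for $j\ge1$, and $\mu_0(L)\le\mu_0(L_0-1)<0$.

Let $\Gamma(\tau,\mu)$ equal $e^{\mu\tau}\mathbf 1_{\tau>0}$ for $\mu<0$, and $-e^{\mu\tau}\mathbf 1_{\tau<0}$ for $\mu>0$. Put
$$
\xi_n(\tau)=\int_n^{n+1}\Gamma(\tau-\tau',\sA_n)\,(1-\sP_n)f(\tau')\,d\tau' .
$$
Then $(\de_\tau-\sA_n)\xi_n=\mathbf 1_{[n,n+1)}(1-\sP_n)f$, and the spectral theorem gives
$$
\|\xi_n(\tau)\|_{L^2}\le Ce^{C_0\bL(n)}\,\d(\bL(n))^a\,e^{-\nu_n|\tau-n|}.
$$
In the variable $t=-\tau$, this is a heat equation whose lower order coefficients are bounded by $Ce^{2\bL(n)}$. We apply interior parabolic estimates on cylinders of radius $ce^{-\bL(n)}$. They give the same bound for $\|\xi_n(\tau)\|_{C^1}$, with a larger absolute $C_0$, as well as local $W^{2,1}_e$ bounds. We set
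$$
\G f=\sum_n\xi_n,\qquad\E f=\sum_n(\sA_n-\sA_\tau)\xi_n+(\sP_\tau-\sP_{\lfloor\tau\rfloor})f .
$$

Since $\dot{\bL}\lesssim\d$, the function $\d^{-0.9}$ is $1$-Lipschitz in $\tau$. Consider first the indices with $|n-\tau|\le\frac12\d^{-0.9}$, where $\d$ is evaluated at $\tau$. For these, the values of $\d$ and $\nu$ at $n$ and at $\tau$ are comparable. Moreover $\sA_n-\sA_\tau$ has order at most one, with coefficients $O(\d|n-\tau|)$. So these terms contribute $O(\d^a\nu^{-1})$ to $\G f$ and $O(\d^{a+1}\nu^{-2})$ to $\E f$.

For the remaining indices, $\d(\bL(n))^{-0.9}\le3|n-\tau|$. By \eqref{rule}, this gives $\nu_n|n-\tau|\ge c|n-\tau|^{1/2}$. All other factors grow at most polynomially in $|n-\tau|$, so the sum of these terms is negligible.

Finally, $\sP_\tau-\sP_{\lfloor\tau\rfloor}$ has norm $O(\d\nu^{-1})$ on $L^\infty$.
\end{proof}

We write $\G_i$ and $\E_i$ for the operators in case $(i)$.

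\section{Existence of the flow}

Let $\mathcal K$ be the set of measurable $\mathbf f=(f_0,\dots,f_4)$, where $f_0$ depends on $\tau$ and the other components on $(\phi,\tau)$, such that
$$
|f_0|\le\varpi,\qquad|f_1|,|f_2|\le\d^{0.99},\qquad|f_3|\le\d^{1.45},\qquad|f_4|\le\d^4 .
$$
This set is convex, and it is compact and metrizable in the weak-$*$ topology of $L^\infty$. Given $\mathbf f\in\mathcal K$, define on $J_j$
$$
g=\frac{\langle f_3,\psi_j(\bL)\rangle}{a_j\|\psi_j(\bL)\|_{L^2}^2}\lesssim\d^{0.95}.
$$
Let $(\lambda,\omega)$ be given by Lemma \ref{le:ode} for the data $(f_0,g)$, and put $L=\bL+\lambda$. By \eqref{lin}, $\dot L\lesssim\d$, so Lemma \ref{le:pde} applies. We set
\begin{equation}\label{fields}
\begin{aligned}
\ell&=L+\G_1f_1,&\qquad b&=\sum_{j\ge1}\chi_j(\bL)\,a_j\,(z+\omega)\,\psi_j(L)+\G_3f_3,\\
h&=\G_2f_2,&\theta&=\Theta+\G_4f_4,\qquad\Theta(\tau)=\int_0^\tau\!\fint f_4 .
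\end{aligned}
\end{equation}
In the $C^1$ norm at each time,
\begin{equation}\label{sizes}
\ell-L\lesssim\d^{0.99},\quad h\lesssim\d^{0.99},\quad\G_3f_3\lesssim\d^{1.05},\quad b\lesssim\d^{1/2},\quad\theta-\Theta\lesssim\d^4 .
\end{equation}

\begin{Theorem}\label{th:exist}
There is $\mathbf f\in\mathcal K$ for which \eqref{fields} solves \eqref{sys} for all $\tau\in\R$. The corresponding map \eqref{ansatz} is a smooth solution of \eqref{flow}.
\end{Theorem}

\begin{proof}
Define $\mathbf f\mapsto\hat{\mathbf f}$ by
\begin{gather*}
\hat f_1=R_1-\E_1f_1,\qquad\hat f_2=R_2,\qquad\hat f_4=R_4,\\
\hat f_0=f_0-\dot L+\pi_L\hat f_1,\qquad\hat f_3=f_3-(\de_\tau-H_L)b+R_3 .
\end{gather*}
At a fixed point, the last three equations of \eqref{sys} hold. So does the first, since $\dot L=\pi_Lf_1$ and hence
$$
(\de_\tau-A_L)\ell=\dot L+f_1-\pi_Lf_1+\E_1f_1=R_1 .
$$

\noindent\textbf{Step 1:} \emph{Bounds for $\hat f_1,\hat f_2,\hat f_4$.}
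By \eqref{pL}, we have $q(1-p)\le Ce^{-2L}$, $q\le Cr^2$, $p\lesssim r^2$ and $p(1-p)\lesssim rs$. So the two terms of $\Phi_2$ and their first derivatives in $(p,q,b,\theta)$, divided by $r^2$, are $O(\d)$ and $O(\d^4)$ respectively. The same holds after a further derivative in $\ell$ or $h$. With \eqref{sizes}, this gives
\begin{gather}
R_1=\frac\eta2\,r^{2K-2}\Pi'(p_L)-\frac{p_Lb^2}{r^2}+O(\d^{1.98}),\label{R1}\\
R_2\lesssim\d,\qquad R_3\lesssim|b|\big(|\ell-L|+b^2\big)+\d^4\lesssim\d^{1.49},\qquad R_4\lesssim\d^{4.5}.\notag
\end{gather}
Also $\E_1f_1\lesssim\d^{1.99}$. Hence $\hat f_1,\hat f_2\lesssim\d$ and $\hat f_4\lesssim\d^{4.5}$.

\noindent\textbf{Step 2:} \emph{Bound for $\hat f_0$.}
By \eqref{R1} and Lemma \ref{le:drift},
$$
\pi_L\hat f_1=D(\bL)+D'(\bL)\lambda-\pi_L\big[p_Lb^2/r^2\big]+O(\d^{1.98}).
$$
Outside $J$ we have $b^2\lesssim\d^{2.1}$. Comparing with \eqref{approx} and \eqref{lin}, we get $\hat f_0\lesssim\d^{1.98}$ there.

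On $J_j$ we have
$$
\pi_L\big[p_Lb^2/r^2\big]=a_j^2B_j(L)\,\chi_j(\bL)^2(z+\omega)^2+O(\d^{1.55}).
$$
Since $z$ is negligible where $\chi_j\ne1$, we have $\chi_j^2(z+\omega)^2=z^2+2z\omega+O(\d^{0.7})$. By the definition of $a_j$,
$$
a_j^2B_j(L)=D(\bL)+O\big(\d\,|\bL-L_j|+\d^{1.85}\big).
$$
Finally $|\bL-L_j|\,z\lesssim\d^{1/2}$ by \eqref{Zest}. It follows that
$$
\pi_L\hat f_1=D(\bL)(1-z^2-2z\omega)+O(\d^{1.5}).
$$
By \eqref{approx} and \eqref{lin}, $\hat f_0\lesssim\d^{1.5}$ on $J$.

\noindent\textbf{Step 3:} \emph{Bound for $\hat f_3$.}
The operator $H_L-H_{\bL}$ is multiplication by $O(\d^{0.85})$. So Lemma \ref{le:pde} gives
$$
(\de_\tau-H_L)\G_3f_3=f_3-\sum_j\chi_j(\bL)\,a_j\,g\,\psi_j(\bL)+O(\d^{1.65}).
$$
Applying $\de_\tau-H_L$ to the $j$-th term of $b$, we obtain
$$
a_j\chi_j\big[\dot z+\dot\omega-\mu_j(L)(z+\omega)\big]\psi_j(L)+a_j\chi_j'\,\dot{\bL}\,(z+\omega)\psi_j(L)+a_j\chi_j(z+\omega)\,\dot L\,\de_L\psi_j(L).
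$$
By \eqref{approx} and \eqref{lin}, the bracket equals $g+O(\lambda^2+|\lambda\omega|+\d^2)=g+O(\d^{1.2})$. The second term is supported where $|\bL-L_j|\ge w_j$, so it is $O(\d^{0.5}\d^{0.6}\d^{0.45})=O(\d^{1.55})$. The third term is $O(\d^{1.5})$. Since $\psi_j(L)-\psi_j(\bL)\lesssim\d^{0.85}$, we conclude that $(\de_\tau-H_L)b=f_3+O(\d^{1.5})$. Hence $\hat f_3\lesssim\d^{1.49}$.

By \eqref{rule}, Steps 1--3 show that $\hat{\mathbf f}\in\mathcal K$.

\noindent\textbf{Step 4:} \emph{Continuity and regularity.}
Let a sequence in $\mathcal K$ converge weakly-$*$. By the integral formulas defining them, $\lambda$, $\omega$ and $\Theta$ converge locally uniformly, and their derivatives converge weakly-$*$. Each $\xi_n$ in the proof of Lemma \ref{le:pde} is locally bounded in $W^{2,1}_e$ for all $e$. So it is relatively compact for locally uniform convergence together with its spatial gradient. Every limit is a bounded solution of the limiting equation with values in the range of $1-\sP_n$, and there is only one such solution. The series over $n$ converge locally uniformly in $\tau$, uniformly on $\mathcal K$. Thus the fields \eqref{fields}, their gradients and the $R_i$ converge locally uniformly, and $\hat{\mathbf f}$ converges weakly-$*$. The Schauder--Tychonoff theorem now provides a fixed point.

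The resulting map $u$ is continuous, $du$ is locally bounded in time, and $\de_tu$ is locally in $L^2$. It solves \eqref{flow} outside $\{rs=0\}$. This set has codimension three, so $u$ is a weak solution on $S^5\times\R$. A weak solution with locally bounded gradient is smooth, by parabolic regularity.
\end{proof}

\section{Proof of Theorem \ref{th:main} and Theorem \ref{th:KL}}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $u$ be given by Theorem \ref{th:exist}. We first determine the motion of $\Theta$. Since $\dot\Theta=\fint R_4$, \eqref{sizes} gives
$$
\dot\Theta=c(\tau)\cos\Theta+O(\d^{8.5}),\qquad c(\tau)=\fint\eta^4q^m(1-p)^{4K}r^{-2}\sin b\ \lesssim\d^{4.5}.
$$
On $P_j$ we have $\ell=L_j+O(\d^{0.85})$, $h=O(\d^{0.99})$ and $b=a_j\psi_j(L_j)+O(\d^{0.85})$. By \eqref{pL}, it follows that
$$
c(\tau)=a_j\,\d_j^4\,I_j+O(\d_j^{4.85})\qquad\text{on }P_j .
$$
The rest of $[\tau_{j-1},\tau_j]$ has length $2\d_j^{-1.1}$. Using \eqref{Tj} for $j\ge j_0$, and $T_j=\d_j^{-3}$ for $j<j_0$, we get
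$$
\int_{\tau_{j-1}}^{\tau_j}\Big|c(\tau)-\frac{\varepsilon_j}{T_j}\Big|\,d\tau\lesssim\d_j^{0.35}\qquad\text{for all }j\ge1 .
$$

Let $S=\operatorname{artanh}(\sin\Theta)$. Then $S(0)=0$ and, as long as $|\Theta|<\pi/2$,
$$
\dot S=c(\tau)+O(\d^{8.5}\cosh S).
$$
By Lemma \ref{le:spec}(1), $\cosh(j+2)\lesssim1$ on $[\tau_{j-1},\tau_j]$. Hence, on this interval and as long as $|S|\le j+2$, \eqref{rule} gives
$$
\Big|S(\tau)-S(\tau_{j-1})-\varepsilon_j\,\frac{\tau-\tau_{j-1}}{T_j}\Big|\le\d_j^{0.3}.
$$
Moreover $\sum_j\d_j^{0.3}\le C\eta^{0.3}\le1$. By induction on $j$, the bound $|S|\le j+2$ is never reached, and
$$
\Big|S(\tau_j)-\sum_{i\le j}\varepsilon_i\Big|\le1\qquad\text{for all }j .
$$
In view of \eqref{signs}, the set of limit points of $\Theta(\tau)$ as $\tau\to+\infty$ is exactly $[-\pi/2,\pi/2]$.

As $\tau\to+\infty$ we have $L\to+\infty$. By \eqref{sizes}, the functions $\ell-L$, $h$, $b$ and $\theta-\Theta$ tend to zero in $C^1$. So if $\Theta$ converges to $\theta_*$ along a sequence, then $u$ converges to $u_{\theta_*}$ in $C^1_{\rm loc}(S^5\setminus\Sigma)$ along the same sequence. Since $\ell$ is bounded below and the gradients of all four fields are bounded, \eqref{ansatz} gives
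$$
|du|\le C/r\qquad\text{on }S^5\times\R .
$$
The function $1/r$ belongs to $L^2(S^5)$. Hence the energy is bounded, and by dominated convergence the limits are strong in $W^{1,2}$. This gives the compactness and identifies the limit points with the maps \eqref{uth}. Finally $\dot\Theta\to0$, so the corresponding time translates of $u$ converge strongly to a static weak solution of \eqref{flow}. Thus each $u_\theta$ is weakly harmonic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:KL}]
The energy is monotone along the flow. So $e(t):=E(u_\theta)-E(u(t))$ is nonnegative and tends to $0$ as $t\to-\infty$. It is positive, since otherwise $u$ would be static on a half-line and would converge.

Choose $\theta_1<\theta_2$ in $(-\pi/2,\pi/2)$ such that $\|u_{\theta'}-u_\theta\|_{W^{1,2}}<\varepsilon/2$ for all $\theta'\in[\theta_1,\theta_2]$. There are intervals $[t_i,t_i']$, with $t_i'\to-\infty$, on which $\Theta$ stays in $[\theta_1,\theta_2]$ and passes from one endpoint to the other. For large $i$, the maps $u(t)$ with $t\in[t_i,t_i']$ are admissible in the statement. Since $\dot e=\|\mathcal T(u)\|_{L^2}^2$, the existence of $\Psi$ would give
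$$
\|u(t_i')-u(t_i)\|_{L^2}\le\int_{t_i}^{t_i'}\|\mathcal T(u)\|_{L^2}\,dt\le\Psi(e(t_i'))-\Psi(e(t_i))\longrightarrow0 .
$$
But the left-hand side tends to $\|u_{\theta_2}-u_{\theta_1}\|_{L^2}>0$, a contradiction.
\end{proof}

\end{document}
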